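\documentclass[a4paper,10pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf{e}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Sharp loss of Sobolev regularity for the 2D Euler equation with bounded and almost bounded vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

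\begin{abstract}
Bru\`e and Nguyen \cite{BN} proved that a solution of the 2D Euler equation with initial vorticity in $L^\infty\cap W^{\alpha,p}$ retains at least $\alpha/(1+Ct)$ derivatives at time $t$. We show that this law is optimal for the Euler equation, up to the value of $C$, at all times and in the whole range $\alpha p<2$. In particular, for every $p<2$ a bounded vorticity in $W^{1,p}$ can leave $BV$ in finite time.

We also show that boundedness is the exact threshold. A vorticity that is allowed to diverge at one point, however slowly, can start in $H^\beta$ for all $\beta<1$ and have no Sobolev regularity of positive order at any positive time.
\end{abstract}

\tableofcontents

\section*{Introduction}

We study the Euler equation on the torus $\T^2=\R^2/\mathbb Z^2$, written for a vorticity $\omega$ with zero mean:
\begin{equation}\label{E}
\begin{dcases}
\partial_t\omega+b\cdot\nabla\omega=0,\qquad b=\nabla^\perp\Delta^{-1}\omega,\\
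\omega(0,\cdot)=\omega_0,
\end{dcases}\tag{E}
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$. By Yudovich's theorem \cite{Y63}, every bounded $\omega_0$ gives rise to a unique bounded solution. It has the form $\omega_t=\omega_0\circ X_t^{-1}$, where $X$ is the flow of $b$. Since $b$ is in general only log-Lipschitz, the regularity of $\omega_t$ may deteriorate, and one would like to know how fast.

Bahouri and Chemin \cite{BC} showed that the Sobolev exponent decays at most exponentially. Bru\`e and Nguyen \cite[Theorem 3.1]{BN} obtained an algebraic law: for $0<\alpha\le1$ and $p\ge1$,
\begin{equation}\label{eq:BN}
\omega_0\in L^\infty\cap W^{\alpha,p}\quad\Longrightarrow\quad
\omega_t\in W^{\alpha_t,p},\qquad \alpha_t=\frac{\alpha}{1+C\norm{\omega_0}_{L^\infty}\alpha p\,t}.
\end{equation}
They also showed that nothing is lost when $\alpha p>2$. For the \emph{linear} transport equation they proved that the rate $1/t$ is optimal, and that a slightly rougher drift can destroy all Sobolev regularity at once, as in \cite{Jabin,ACM}. Those examples rely on the freedom to prescribe the drift at every time. In \eqref{E} only the initial datum is at our disposal.

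\paragraph*{}
In this paper we prove that both phenomena occur for the Euler equation. Our first result is the converse of \eqref{eq:BN}.

\begin{theorem}\label{th:bounded}
Let $0<\alpha\le1$ and $p\ge1$ satisfy $\alpha p<2$. There exist $c=c(\alpha,p)>0$ and $\omega_0\in W^{\alpha,p}(\T^2)$, smooth outside the origin and with $\norm{\omega_0}_{L^\infty}\le1$, such that the solution of \eqref{E} has the following properties for all $t>0$ and $s\in(0,1]$:
\begin{itemize}
\item[(i)] $\omega_t\notin W^{s,p}(\T^2)$ if $s\ge\dfrac{\alpha}{1+ct}$;
\item[(ii)] $\omega_t\notin W^{s,1}(\T^2)$ if $s\ge\dfrac1{ct}$, and $\omega_t\notin BV(\T^2)$ if $t\ge\dfrac1c$.
\end{itemize}
\end{theorem}

For this solution the number of derivatives in $L^p$ therefore lies between $\alpha/(1+Ct)$ and $\alpha/(1+ct)$ at every time.

The second result concerns mildly unbounded vorticities. Recall that if $\norm{\omega_0}_{L^q}\lesssim\log q$ for $q\ge2$, then \eqref{E} has exactly one weak solution obeying a bound of the same form uniformly in time, and its $L^q$ norms do not increase (see \cite{Y95,CS}). We call this the Yudovich uniqueness class.

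\begin{theorem}\label{th:unbounded}
Let $H:(0,1)\to(0,\infty)$ satisfy $H(r)\to\infty$ as $r\to0$. There exists $\omega_0$ in the Yudovich uniqueness class, smooth outside the origin, such that
\[
|\omega_0(x)|\le H(|x|),\qquad \omega_0\in W^{1,p}(\T^2)\quad\forall p\in[1,2),
\]
and the solution of \eqref{E} satisfies
\[
\omega_t\notin W^{s,q}(\T^2)\qquad\forall t>0,\quad\forall s>0,\quad\forall q\ge1.
\]
\end{theorem}

By Sobolev embedding this datum belongs to $H^\beta$ for every $\beta<1$. For unbounded vorticities, regularity of logarithmic order is known to propagate \cite{CCS}. Theorem \ref{th:unbounded} shows that no positive order does.

\paragraph*{}
We now compare these statements with the known examples. At critical regularity, Bourgain and Li \cite{BL} and Elgindi and Jeong \cite{EJ17} constructed vorticities that leave $H^1$.

For bounded vorticity below critical regularity, Jeong \cite{Jeong} found data in $W^{1,p}$, with $p$ close to $2$, whose gradient loses integrability on a short time interval. The exponents excluded there are all larger than $1$. De Nitti, Meyer and Seis \cite{DMS} identified the regularity that is propagated without any loss, and showed that $H^s$ norms with $s<1/2$ can blow up instantly. These works leave open whether a bounded vorticity starting in $W^{1,p}$, $p>1$, can ever leave $W^{1,1}$, and whether the Sobolev exponent can tend to zero.

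For unbounded vorticity, C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski \cite{CMO} constructed solutions in the plane that start in $H^\beta$, $0<\beta<1$, and instantly leave $H^{\beta'}$ for $\beta'>\beta(2-\beta)/(2-\beta^2)$. Theorem \ref{th:unbounded} replaces this gap with a total loss, and does so inside the uniqueness class.

Elgindi and Jeong \cite[Section 4.1]{EJ17} asked whether a bounded vorticity in $H^1$ can leave every $W^{1,p}$, $p>1$, in finite time. Our theorems give a positive answer as soon as one relaxes either hypothesis, $H^1$ to $W^{1,p}$ with $p<2$, or both by an arbitrarily small amount. We do not settle the endpoint $H^1\cap L^\infty$ itself: our constant $c$ tends to zero as $\alpha p\to2$.

\paragraph*{}
We close with the idea of the proof. To reach the rate $1/t$, a set of area $A$ must be stretched by a factor $A^{-ct}$. A vorticity that is odd in both variables and occupies $N$ dyadic scales generates a strain of size $N$ near the origin; this is the mechanism of \cite{BC,KS}. Heuristically, however, one passage through a hyperbolic point stretches a set of area $A$ by no more than $1/A$, because the set then leaves the region of large strain. We have to keep the set in that region and fold it many times. This is done in two steps.

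First we show that \emph{the large strain can be prescribed as a function of time}, and in particular can change sign as often as we wish. Vorticities of the form $\Omega(t,\frac{\log x_1}N,\frac{\log x_2}N)$ obey a simple equation in the limit $N\to\infty$, and for this equation the control problem has an explicit solution. The limit is valid on arbitrarily long time intervals. The reason is that in logarithmic coordinates the Biot--Savart operator has norm $O(N)$ on $L^\infty$, while the profile has Lipschitz constant $O(1/N)$.

An oscillating linear strain undoes its own stretching. So, as a second step, we place two very weak wave packets near the origin. When the strain has flattened the configuration horizontally, the first packet acts, in the coordinates moving with the strain, as a strong sinusoidal shear. When the flattening is vertical, the second packet acts as a shear in the other direction. The alternation stretches and folds a small square with Lyapunov exponent of order $N$. A third, much weaker piece of vorticity placed in that square loses regularity at the required rate.

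Several ingredients come from earlier work. The leading term of the Biot--Savart law is the one isolated by Kiselev and \v Sver\'ak \cite{KS} and Zlato\v s \cite{Z}. Reduced equations for the interaction of many scales appear in \cite{KT} and \cite[Section 6.2]{EJ19}, and slow dependence on $\log|x|$ is the small parameter of \cite{Elgindi}. Alternating sinusoidal shears are a classical mixing device \cite{P}, which we analyze by the usual cone argument. Detecting a large deformation through a small oscillating perturbation is the method of \cite{BL}.

\paragraph{Notations.}
We write $f_t=f(t,\cdot)$, we denote by $\dist$ the distance on $\T^2$ and by $B_r$ the ball of radius $r$ centered at the origin. For $0<s\le1$ and $q\ge1$ we set
\[
[f]_{s,q}:=\sup_{0<|h|\le1}|h|^{-s}\norm{f(\cdot+h)-f}_{L^q(\T^2)}.
\]
This quantity is nondecreasing in $s$ and $q$. It is finite if $f\in W^{s,q}$, and $[f]_{1,1}$ is finite if $f\in BV$.

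A function is \emph{odd-odd} if it is odd in each variable. This symmetry is preserved by \eqref{E}, and we describe such functions only in the quadrant $Q=(0,\infty)^2$. We call $\mathcal D$ the space of smooth odd-odd functions on $\T^2$ that vanish near the origin.

In $Q$ we use the coordinates $\xi=(\log x_1,\log x_2)$, in which a velocity $b$ becomes
\[
V:=(b_1/x_1,\ b_2/x_2).
\]
For a bounded $f$ with compact support in $\R^2$, we denote by $b[f]$ the velocity given by the Biot--Savart law of the plane and by $V[f]$ its expression in these coordinates. Finally, $\e:=(1,-1)$.

\section{Loss of regularity}\label{sec:loss}

Both theorems follow from a norm inflation statement for smooth solutions.

\begin{proposition}\label{prop:inflation}
Let $0<\alpha\le1\le p$ with $\alpha p<2$. There exists $M=M(\alpha,p)\ge1$ with the following property. Let $\bar\omega\in\mathcal D$, $\tau>0$ and $s\in(0,1]$, and assume that either
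\begin{itemize}
\item[(a)] $q=p$ and $s=\alpha\big(1+\min\{\tau,1\}/M\big)^{-1}$, or
\item[(b)] $q=1$ and $s\tau\ge M$.
\end{itemize}
Then for all large $N$ there exists $f_N\in\mathcal D$ with
\[
\supp f_N\subset B_{e^{-N}},\qquad\norm{f_N}_{L^\infty}\le1,\qquad\lim_{N\to\infty}\norm{f_N}_{W^{\alpha,p}}=0,
\]
such that the solution $\omega^N$ of \eqref{E} with datum $\bar\omega+f_N$ satisfies
\[
\lim_{N\to\infty}\ \inf_{t\in[\tau,2\tau]}[\omega^N_t]_{s,q}=\infty.
\]
\end{proposition}

The proof occupies Sections \ref{sec:strain} and \ref{sec:folding}. We first derive the consequences, by a Baire category argument.

Let $\mathcal X$ be a set of data satisfying $\norm{\omega_0}_{L^q}\le C\log q$ for $q\geq 2$, with a common constant. Endow it with a metric whose convergence implies convergence in $L^1$. Then the sets
\begin{equation}\label{eq:closed}
E_j(s,q,\tau):=\{\omega_0\in\mathcal X:\ [\omega_t]_{s,q}\le j\ \text{ for some }t\in[\tau,2\tau]\}
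\end{equation}
are closed. Indeed, if the data converge, then by compactness and uniqueness the solutions converge in $C([0,2\tau];H^{-1})$. They are bounded in $L^2$, and $[\,\cdot\,]_{s,q}$ is weakly lower semicontinuous.

\begin{proof}[Proof of Theorem \ref{th:bounded}]
Let $\mathcal X$ be the closure of $\mathcal D_1:=\{f\in\mathcal D:|f|\le1\}$ in the Fr\'echet space $W^{\alpha,p}(\T^2)\cap C^\infty(\T^2\setminus\{0\})$. Take $\bar\omega\in\mathcal D_1$ and $(s,q,\tau)$ as in Proposition \ref{prop:inflation}. For large $N$ the supports of $\bar\omega$ and $f_N$ are disjoint. Hence $\bar\omega+f_N\in\mathcal D_1$ and $\bar\omega+f_N\to\bar\omega$ in $\mathcal X$. It follows that $E_j(s,q,\tau)$ has empty interior.

We apply Baire's theorem with $j\in\mathbb N$ and $\tau\in2^{\mathbb Z}$, using case (a) for all $\tau$ and case (b) with $s=M/\tau$ for $\tau\ge M$. We obtain $\omega_0\in\mathcal X$ such that, for all $t>0$ and $s\le1$,
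\[
[\omega_t]_{s,p}=\infty\quad\text{if }s\ge\frac{\alpha}{1+\min\{t/2,1\}/M},
\qquad\quad
[\omega_t]_{s,1}=\infty\quad\text{if }s\ge\frac{2M}t.
\]
Set $c:=\alpha/(4M^2)$. The second property gives (ii). It also gives (i) for $t\ge4M/\alpha$, because then $2M/t\le\alpha/(1+ct)$. For $t\le4M/\alpha$ we have $\min\{t/2,1\}/M\ge ct$, and (i) follows from the first property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:unbounded}]
We may assume $H(r)\le\log\log(10/r)$. Then every function bounded by $H(|x|)$ has $L^q$ norm at most $C\log q$. Let $\mathcal X$ be the closure of $\mathcal D_H:=\{f\in\mathcal D:|f(x)|\le H(|x|)\}$ in the Fr\'echet space $\bigcap_{p<2}W^{1,p}(\T^2)\cap C^\infty(\T^2\setminus\{0\})$. By Baire's theorem it suffices to show that $E_j(s,1,\tau)$ has empty interior for all $j$, $s\in(0,1]$ and $\tau>0$.

Consider a neighborhood of some $\bar\omega\in\mathcal D_H$. We may assume that it is defined by one $W^{1,p}$ norm and one seminorm of $C^\infty(\T^2\setminus\{0\})$. Choose $A$ with $As\tau\ge M(1,p)$, and apply Proposition \ref{prop:inflation}(b) to $\bar\omega/A$ and $A\tau$. The function $A\,\omega^N_{At}$ solves \eqref{E} with datum $\bar\omega+Af_N$, so this datum is not in $E_j(s,1,\tau)$ for large $N$. On the other hand $H(|x|)\ge A$ on $\supp f_N$ for large $N$. Hence the datum belongs to $\mathcal D_H$ and to the given neighborhood.
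\end{proof}

It is shown in \cite{BN} that $X_t$ and $X_t^{-1}$ are Sobolev maps up to a time of order $\norm{\omega_0}_{L^\infty}^{-1}$. For Euler flows this restriction is necessary.

\begin{corollary}
There exist $C>0$ and a solution of \eqref{E} with $\norm{\omega_0}_{L^\infty}\le1$ such that
\[
\sup_{0<|h|\le1}|h|^{-s}\int_{\T^2}\dist\big(X_t^{-1}(x+h),X_t^{-1}(x)\big)\di x=\infty
\qquad\text{whenever }\ C/t<s\le1.
\]
In particular $X_t^{-1}$ does not have bounded variation for $t>C$.
\end{corollary}

\begin{proof}
Take $\omega_0$ from Theorem \ref{th:bounded} with $\alpha=1$ and $p=3/2$. By \cite{Haj} there is $g\in L^{3/2}$ such that $|\omega_0(x)-\omega_0(y)|\le\dist(x,y)(g(x)+g(y))$. As $|\omega_0|\le1$, we also have $|\omega_0(x)-\omega_0(y)|^2\le2\dist(x,y)(g(x)+g(y))$. If the supremum is finite, the Cauchy--Schwarz inequality and incompressibility give $[\omega_t]_{s/2,1}<\infty$. Then $\omega_t\in W^{s',1}$ for all $s'<s/2$, which forces $s\le2/(ct)$.
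\end{proof}

\begin{remark}
The behavior in Theorem \ref{th:bounded} is generic under the symmetry. When $\alpha p<2$, mollifying and cutting off near the origin shows that $\mathcal D_1$ is dense among the odd-odd functions of $W^{\alpha,p}$ bounded by $1$. Running the proof in that complete metric space, we find that (i) and (ii) hold on a residual subset of it.
\end{remark}

\begin{remark}
Both theorems hold in $\R^2$, with data supported in $B_{1/2}$. The domain enters the construction only through the harmonic remainder in \eqref{eq:split}, which has the same properties in the plane.
\end{remark}

\section{Euler flows with prescribed strain}\label{sec:strain}

From now on $N$ is a large parameter and $t$ ranges in a fixed interval $[0,T]$. The constants in $\lesssim$, $\simeq$, $O(\cdot)$ and those called $C$ may depend on all the objects fixed before $N$, including $T$, but not on $N$.

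\subsection{The limit equation}

Lemma \ref{lem:slow} suggests that a vorticity of the form $\frac\pi2\Omega(t,\xi/N)$ evolves, to leading order, according to
\begin{equation}\label{L}
\begin{dcases}
\partial_t\Omega+\Lambda\big(t,\max\{y_1,y_2\}\big)\,\e\cdot\nabla_y\Omega=0,\qquad y\in\R^2,\\
\Lambda(t,\sigma)=\int_\sigma^\infty\Omega(t,\sigma',\sigma')\di\sigma'.
\end{dcases}\tag{L}
\end{equation}
Here $N\Lambda(t,\sigma)$ represents the strain at distance $e^{N\sigma}$ from the origin. Its value at the innermost scales can be chosen freely.

\begin{proposition}\label{prop:limit}
Let $\lambda\in C_c^\infty((0,\infty))$ with $|\lambda|\le1/8$. Then \eqref{L} has a Lipschitz solution on $[0,T]\times\R^2$, with smooth initial datum, such that
\[
|\Omega|\le\tfrac12,\qquad\supp\Omega_t\subset[-7,4]^2,\qquad\Lambda(t,\sigma)=\lambda(t)\quad\text{for }\sigma\le-3.
\]
\end{proposition}

\begin{proof}
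Let $S$ be smooth and nonincreasing, with $S=1$ on $(-\infty,-1]$, $S=0$ on $[0,\infty)$, $\supp S'\subset(-1,0)$ and $|S'|\le2$. We \emph{define}
\[
\Lambda(t,\sigma):=\tfrac14S(\sigma)+\lambda(t)S(\sigma+1)-\tfrac14S(\sigma+2).
\]
We then need a solution of the first equation in \eqref{L} that equals $-\partial_\sigma\Lambda$ on the diagonal.

Write $y=(m+\ell,m-\ell)$. The characteristics are given by
\[
\dot m=0,\qquad\dot\ell=\Lambda(t,m+|\ell|),
\]
and their flow is bi-Lipschitz. Let $\eta\in C_c^\infty((-4,4))$ satisfy $0\le\eta\le1$ and $\eta=1$ on $[-3,3]$, and set
\[
\Omega^{(1)}:=\tfrac14\big(S'(m+2)-S'(m)\big)\,\eta(\ell).
\]
This is a steady solution of the transport equation. Indeed, where $\partial_\ell\Omega^{(1)}\ne0$ we have $m\ge-3$ and $|\ell|\ge3$, so the velocity vanishes.

For $m\in(-2,-1)$ the speed on the diagonal is $\Lambda(t,m)\ge1/8$. A characteristic at such a level therefore meets the diagonal at most once. If it does so at a time $t_*>0$, we set
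\[
\Omega^{(2)}:=-\lambda(t_*)S'(m+1)
\]
along the whole characteristic. On all other characteristics we set $\Omega^{(2)}:=0$.

Before time $t_*$ such a characteristic solves the smooth equation $\dot\ell=\Lambda(t,m-\ell)$, and it crosses the diagonal transversally. Hence $(m,t_*)\mapsto(m,\ell(0))$ is a smooth diffeomorphism of $(-2,-1)\times(0,\infty)$ onto an open set. Since $\lambda(t_*)S'(m+1)$ has compact support there, $\Omega^{(2)}_0$ is smooth and $\Omega^{(2)}$ is Lipschitz. These characteristics stay in $\{m+|\ell|\le0\}$, because the velocity vanishes outside this set.

The sum $\Omega:=\Omega^{(1)}+\Omega^{(2)}$ equals $-\partial_\sigma\Lambda(t,m)$ on the diagonal. The two summands have disjoint supports contained in $\{-3\le m\le0,\ |\ell|\le4\}$, and the stated bounds follow.
\end{proof}

\subsection{Back to the Euler equation}

Fix $K\ge50$, $\bar\omega\in\mathcal D$, and $\lambda$, $\Omega$ as above. Set
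\[
g_N(t,x):=\frac\pi2\,\Omega\Big(t,\frac{\xi_1}N+K,\frac{\xi_2}N+K\Big),
\qquad
\Sigma:=\{\xi:\ |\xi_i+2KN|\le10N,\ i=1,2\}.
\]

\begin{proposition}\label{prop:strain}
Let $\omega^{\rm in}_0$ be smooth, odd-odd and supported in $\Sigma$, with $|\omega_0^{\rm in}|\le1/N$. Let $\omega$ solve \eqref{E} with datum $\bar\omega+g_N(0,\cdot)+\omega_0^{\rm in}$, and set $\omega^{\rm in}_t:=\omega^{\rm in}_0\circ X_t^{-1}$. Then, for large $N$, the velocity satisfies
\[
V=\gamma(t)\,\e+V[\omega_t^{\rm in}]+R\qquad\text{on }[0,T]\times\Sigma,
\]
where
\[
\gamma(t)=N\lambda(t)+O(1),\qquad|R|+|\nabla_\xi R|+|\nabla^2_\xi R|\lesssim e^{-50N}.
\]
\end{proposition}

\begin{proof}
Let $\omega^{\rm str}_t:=g_N(0,\cdot)\circ X_t^{-1}$. The flow fixes the origin and is bi-H\"older uniformly in $N$, because $\omega$ is uniformly bounded. So there is $r_0\in(0,1/4)$, independent of $N$, such that $\bar\omega\circ X_t^{-1}$ vanishes in $B_{r_0}$, while $\omega^{\rm str}_t$ and $\omega^{\rm in}_t$ are supported in $B_{r_0/2}$ for large $N$.

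In $B_{r_0}$ the stream function of $\omega_t$ differs from the Newtonian potential of $\omega_t^{\rm str}+\omega_t^{\rm in}$ by a uniformly bounded odd-odd harmonic function. Such a function is $x_1x_2$ times a smooth function that is even in each variable. Therefore, in $B_{r_0/2}$,
\begin{equation}\label{eq:split}
V=V[\omega_t^{\rm str}]+V[\omega_t^{\rm in}]+\gamma_0(t)\,\e+O(|x|^2),\qquad|\gamma_0|\lesssim1,
\end{equation}
and the $\xi$-derivatives of the last term are also $O(|x|^2)$.

Set $E:=\omega^{\rm str}-g_N$ and $\bar V:=N\Lambda(t,\max\{\xi_1,\xi_2\}/N+K)\,\e$. We apply Lemma \ref{lem:slow} to $g_N$, and Lemma \ref{lem:basic}(i) to $E$ and $\omega^{\rm in}$. This gives
\begin{equation}\label{eq:VVbar}
|V-\bar V|\lesssim1+N\norm{E_t}_{L^\infty}\qquad\text{for }\xi\in[-3KN,-N]^2.
\end{equation}
This square contains $\Sigma$ and the support of $g_N$. By \eqref{L} we have $\partial_tg_N+\bar V\cdot\nabla_\xi g_N=0$, whence
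\[
\partial_tE+V\cdot\nabla_\xi E=-(V-\bar V)\cdot\nabla_\xi g_N,\qquad E_0=0.
\]
Since $|\nabla_\xi g_N|\lesssim1/N$, we get
\[
\norm{E_t}_{L^\infty}\lesssim\int_0^t\Big(\frac1N+\norm{E_{t'}}_{L^\infty}\Big)\di t'.
\]
Gr\"onwall's lemma yields $\norm{E_t}_{L^\infty}\lesssim1/N$, so the right hand side of \eqref{eq:VVbar} is $O(1)$.

The field $\bar V$ is Lipschitz in $\xi$ uniformly in $N$. Thus the trajectories of $V$ and $\bar V$ issuing from the same point of $\supp g_N(0,\cdot)$ remain at distance $O(1)$. In particular $\omega^{\rm str}_t$ vanishes for $|x|\le r:=e^{-(K+8)N}$. On $\Sigma$ we have $|x|^2/r^2\lesssim e^{-2(K-18)N}\le e^{-50N}$. Lemma \ref{lem:far}(ii) and \eqref{eq:split} now give the decomposition of $V$ and the bound on $R$.

Finally, on $\Sigma$ we have $\bar V=N\lambda(t)\,\e$ and $|V[\omega^{\rm in}_t]|\lesssim1$. Hence \eqref{eq:VVbar} gives $\gamma=N\lambda+O(1)$.
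\end{proof}

\section{Stretching and folding}\label{sec:folding}

In this section we prove Proposition \ref{prop:inflation}, with
\[
K:=50+\frac{20}{2/p-\alpha},\qquad M:=\frac{240(4K+65)}\alpha,\qquad T:=2\tau.
\]
The function $\lambda$ will be chosen in Subsection \ref{subsec:end}. For now we only require that $\Phi(t):=\int_0^t\lambda$ satisfies $|\Phi|\le7$.

\subsection{The initial datum}

Set
\[
\eps:=e^{-N},\qquad\rho:=\eps^{2K},\qquad a:=\eps^{50},
\]
and define a frequency $k$ by
\begin{equation}\label{eq:k}
a\,(k/\rho)^\alpha(\rho\eps^5)^{2/p}=1/N.
\end{equation}
For large $N$ this implies
\begin{equation}\label{eq:kbounds}
k\ge\eps^{-50},\qquad\rho/k\ge\eps^{(4K+60)/\alpha}\ge\eps^{M/20}.
\end{equation}
Let $\chi\in C_c^\infty((-2,2))$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. In the variables $\zeta_i=\log(x_i/\rho)$ we define
\begin{align*}
\omega^1_0(\zeta)&:=\eps^{10}\,\chi(\zeta_1/\eps^5)\,\chi(\zeta_2+N)\cos(\zeta_1/\eps^{13}),\qquad
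\omega_0^2(\zeta_1,\zeta_2):=\omega^1_0(\zeta_2,\zeta_1),\\
\theta_0(\zeta)&:=a\,\chi(4\zeta_1/\eps^5)\,\chi(4\zeta_2/\eps^5)\sin(k\zeta_2).
\end{align*}
The packets $\omega^1$ and $\omega^2$ will produce the shears, and $\theta$ will be mixed by them. We take
\[
\omega_0^{\rm in}:=\omega_0^1+\omega_0^2+\theta_0,\qquad f_N:=g_N(0,\cdot)+\omega_0^{\rm in}.
\]
The four pieces have disjoint supports. So $f_N\in\mathcal D$, $|f_N|\le1$ and $\supp f_N\subset B_\eps$.

If $|f|\le A$ and $|\nabla_xf|\lesssim A/l$ with $l\le1$, interpolation gives $\norm f_{W^{\alpha,p}}\lesssim Al^{-\alpha}|\supp f|^{1/p}$. Hence
\[
\norm{g_N(0,\cdot)}_{W^{\alpha,p}}\lesssim\eps^{K(2/p-\alpha)-17},\qquad
\norm{\omega_0^i}_{W^{\alpha,p}}\lesssim\eps^{-3}\rho^{2/p-\alpha},\qquad
\norm{\theta_0}_{W^{\alpha,p}}\lesssim1/N.
\]
By the choice of $K$, all three tend to zero.

Let $\omega$ be the solution with datum $\bar\omega+f_N$, and let $\omega^1_t$, $\omega_t^2$, $\theta_t$ be the pieces transported by its flow. With $\gamma$ as in Proposition \ref{prop:strain}, set
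\[
\Gamma(t):=\int_0^t\gamma=N\Phi(t)+O(1).
\]
We extend the coordinates $\zeta$ to positive times by
\[
x_1=\rho\,e^{\Gamma(t)+\zeta_1},\qquad x_2=\rho\,e^{-\Gamma(t)+\zeta_2}.
\]
Unless stated otherwise, functions are now regarded as functions of $\zeta$ and derivatives are taken in $\zeta$. For $|\zeta_1|,|\zeta_2|\le2N$ the point $\xi$ lies in $\Sigma$, and particles move with velocity
\[
v:=V[\omega^1_t]+V[\omega^2_t]+V[\theta_t]+R.
\]
The flow preserves the measure $\di x=\rho^2e^{\zeta_1+\zeta_2}\di\zeta$.

\subsection{The velocity in the moving coordinates}

Consider the rectangles
\[
D:=[-\eps^5,\eps^5]^2,\qquad D^1:=\{|\zeta_1|\le3\eps^5,\ |\zeta_2+N|\le3\},
\]
and let $D^2$ be obtained from $D^1$ by exchanging the coordinates. We first show that the two packets are almost frozen.

\begin{lemma}\label{lem:frozen}
For $t\le T$ and $i=1,2$ we have $\supp\theta_t\subset D$, $\supp\omega^i_t\subset D^i$ and
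\[
\norm{\omega_t^i-\omega_0^i}_{L^\infty}\lesssim N\eps^{12}.
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:basic}(i) gives $|v|\lesssim N\eps^{10}$, and the inclusions follow.

On $D^1$ the component $v_1$ is much smaller. In the variable $x$, the set $D^1$ lies in a vertical strip of width $O(\eps^5x_1)$. So $|V_1[\omega^1_t]|\lesssim N\eps^{15}$ by Lemma \ref{lem:basic}(ii). For $x\in D^1$ and $x'\in D^2$ we have $x_1'\le x_1/2$ and $x_2\le x_2'/2$. So $|V[\omega^2_t]|\lesssim\eps^{15}$ by Lemma \ref{lem:far}(i). The remaining terms are $O(N\eps^{50})$.

Thus, along trajectories in $D^1$, the coordinate $\zeta_1$ varies by $O(N\eps^{15})$ and $\zeta_2$ by $O(N\eps^{10})$. Since $|\partial_1\omega_0^1|\lesssim\eps^{-3}$ and $|\partial_2\omega^1_0|\lesssim\eps^{10}$, the estimate for $\omega^1$ follows. The case of $\omega^2$ is symmetric.
\end{proof}

\begin{lemma}\label{lem:shear}
The following estimates hold on $D$ for $t\le T$.
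\begin{itemize}
\item[(i)] $|\nabla^2v|\lesssim\eps^{-16}+\eps^{-29}\norm{\nabla\theta_t}_{L^\infty}$.
\item[(ii)] If $|\Phi(t)|\le3$, then $|\nabla v|\lesssim\eps^6$.
\item[(iii)] If $\Phi(t)\ge3$, then $|v_1|\lesssim\eps^{15}$, $|\partial_1v_1|+|\partial_2v_1|+|\partial_2v_2|\lesssim\eps^6$, and
\[
\partial_1v_2=\frac{c_0}\eps\,re^{-r}\cos(\zeta_1/\eps^{13})+O(N),
\qquad r:=\eps^{-13}\frac{x_2}{x_1},\qquad c_0:=\int_\R e^{2\sigma}\chi(\sigma)\di\sigma.
\]
If $\Phi(t)\le-3$, the same holds with the two indices exchanged and $c_0$ replaced by $-c_0$.
\end{itemize}
\end{lemma}

\begin{proof}
On $D$ the aspect ratio $\mu:=x_1/x_2$ satisfies $\mu\simeq\eps^{-2\Phi(t)}$. In particular $\mu^{\pm1}\lesssim\eps^{-14}$.

\emph{Step 1: the field of $\theta$.} We use two classical facts (see \cite{MB}). The first is the double exponential bound for smooth solutions of \eqref{E}. Since $\omega_0$ is bounded and $\norm{\omega_0}_{C^3}\le e^{CN}$, it gives $\norm{\theta_t}_{C^2_x}\le\norm{\omega_t}_{C^2_x}\le e^{CN}$. The second is the inequality
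\[
\norm{\nabla_xb[f]}_{L^\infty}\lesssim\norm f_{L^\infty}\log\big(2+\norm f_{C^1_x}/\norm f_{L^\infty}\big),\qquad\supp f\subset B_1.
\]
Applied to $\theta_t$ and to its gradient, it yields $|\nabla_xb[\theta_t]|\lesssim Na$ and $|\nabla_x^2b[\theta_t]|\lesssim N\norm{\nabla_x\theta_t}_{L^\infty}$. Changing variables, we obtain on $D$
\begin{equation}\label{eq:self}
|\nabla V[\theta_t]|\lesssim N\eps^{-14}a,\qquad|\nabla^2V[\theta_t]|\lesssim N\eps^{-28}\norm{\nabla\theta_t}_{L^\infty}.
\end{equation}

\emph{Step 2: a source in $D^1$.} Let $f$ be supported in $D^1$ and let $x\in D$. If $\mu\le1$, every $x'\in D^1$ satisfies $|x-x'|\ge x_2/2\ge\frac14\max\{|x|,|x'|\}$. Lemma \ref{lem:far}(i) then gives
\begin{equation}\label{eq:off}
|V[f]|+|\nabla V[f]|+|\nabla^2V[f]|\lesssim\eps^5\norm f_{L^\infty}.
\end{equation}
If $\mu\ge1$ we use Lemma \ref{lem:flat} with $\delta\simeq\eps x_2$, which gives $|\nabla_x^jb[f]|\lesssim\eps^2x_2^{1-j}\norm f_{L^\infty}$. In the variables $\zeta$ this means
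\begin{equation}\label{eq:on}
\mu|V_1[f]|+|\nabla V_1[f]|+|\partial_2V_2[f]|+\mu^{-1}|\partial_1V_2[f]|+\mu^{-2}|\nabla^2V[f]|\lesssim\eps^2\norm f_{L^\infty}.
\end{equation}
Symmetric bounds hold for sources in $D^2$. We apply these estimates to $\omega_t^1$ and $\omega^2_t$, which are bounded by $\eps^{10}$, and add \eqref{eq:self} and the bound on $R$. This proves everything except the formula for $\partial_1v_2$.

\emph{Step 3: the shear.} Let $\Phi(t)\ge3$, so that $\eps^{-6}\lesssim\mu\lesssim\eps^{-14}$. By Lemma \ref{lem:frozen} and \eqref{eq:on}, the difference $\omega^1_t-\omega^1_0$ contributes $O(N\eps^{14}\mu)=O(N)$ to $\partial_1v_2$. Hence
\[
\partial_1v_2=\mu\,\partial_{x_1}b_2[f]+O(N),
\]
where $f$ is the profile $\omega_0^1(\zeta)$, written in the variable $x$ at time $t$.

For $|z|\le\mu/2$, the point $x'=(x_1-x_2z,x_2')$ has first coordinate $\zeta_1'=\zeta_1-z/\mu+O(z^2/\mu^2)$. Since $\chi(\zeta_1/\eps^5)=1$, we find
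\[
f(x')=\eps^{10}\chi(\zeta_2'+N)\Big[\cos(\zeta_1/\eps^{13}-rz)+O\Big(\frac{|z|}{\eps^5\mu}+\frac{z^2}{\eps^{13}\mu^2}\Big)\Big].
\]
For $|z|>\mu/2$ the same formula holds trivially. We insert it into \eqref{eq:flat}, where $\kappa(z)=z(1+z^2)^{-2}$. We use $|\kappa'(z)|\lesssim(1+z^4)^{-1}$ and the identities
\[
\frac1{x_2^2}\int_0^\infty\chi(\zeta_2'+N)\,x_2'\di x_2'=c_0\eps^2e^{-2\zeta_2},
\qquad
\frac2\pi\int_\R\kappa'(z)\cos(\phi-rz)\di z=r^2e^{-r}\cos\phi.
\]
The second one follows from $\int_\R(1+z^2)^{-1}\cos(rz)\di z=\pi e^{-r}$ by two integrations by parts. The result is
\[
\mu\,\partial_{x_1}b_2[f]=c_0e^{-2\zeta_2}\eps^{12}\mu\,r^2e^{-r}\cos(\zeta_1/\eps^{13})+O\big(\eps^7+\eps^{-1}\mu^{-1}+\eps^{14}\mu\big).
\]
We conclude because $\mu r=\eps^{-13}$ and $e^{-2\zeta_2}=1+O(\eps^5)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:inflation}}\label{subsec:end}

Along a trajectory starting in $\supp\theta_0$, the vector $w:=\nabla\theta_t$ solves
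\begin{equation}\label{eq:w}
\dot w_j=-\partial_jv_1\,w_1-\partial_jv_2\,w_2,\qquad j=1,2.
\end{equation}
Let $U(t,t')$ be the solution operator of this linear system. Let $\mathcal U(t,t')$ be the maximum of $1$ and the supremum of $|U(t,t')|$ over all such trajectories.

We have $\norm{\nabla\theta_t}_{L^\infty}\lesssim ak\,\mathcal U(t,0)$. Lemma \ref{lem:shear}(i) and \eqref{eq:kbounds} then give $|\nabla^2v|\lesssim k\,\mathcal U(t,0)$ on $D$. Differentiating the transport equation twice and using Duhamel's formula, we obtain along each trajectory
\[
\nabla^2\theta_t=U(t,0)\nabla^2\theta_0\,U(t,0)^{\mathsf T}-\int_0^tU(t,t')\big(w_1\nabla^2v_1+w_2\nabla^2v_2\big)U(t,t')^{\mathsf T}\di t'.
\]
Consequently
\begin{equation}\label{eq:hessian}
\norm{\nabla^2\theta_t}_{L^\infty}\lesssim ak^2\sup_{t'\le t}\ \mathcal U(t,t')^2\,\mathcal U(t',0)^2.
\end{equation}

Let $P$ be the set of $\zeta\in[-\eps^5/4,\eps^5/4]^2$ such that $|\cos(k\zeta_2)|\ge1/2$. Its measure in $\zeta$ is $\simeq\eps^{10}$. On $P$ we have $w_1(0)=0$ and $|w_2(0)|\ge ak/2$. Note also that $\omega_t=\theta_t$ for $|\zeta|\le1$.

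\paragraph{Case (a).}
Set $\tau':=\min\{\tau,1\}$. Choose $\lambda\in C_c^\infty((0,\tau))$ with $0\le\lambda\le1/8$ and $\int\lambda=\tau'/10$. By Lemma \ref{lem:shear}(ii) we have $U=\mathrm{Id}+O(\eps^6)$. Hence $|\partial_2\theta_t|\ge ak/4$ on the image of $P$ under the flow, and $|\nabla^2\theta_t|\lesssim ak^2$.

For $t\in[\tau,2\tau]$ take $h:=(0,\rho e^{-\Gamma(t)}/(Nk))$. On $D$, translating $x$ by $h$ increases $\zeta_2$ by an amount $\simeq1/(Nk)$. Taylor's formula gives $|\omega_t(x+h)-\omega_t(x)|\gtrsim a/N$ on a set of area $\gtrsim\rho^2\eps^{10}$. Using \eqref{eq:k}, \eqref{eq:kbounds} and $\alpha-s=s\tau'/M$, we conclude that
\[
[\omega_t]_{s,p}\gtrsim N^{-2}(\rho/k)^{\alpha-s}e^{s\Gamma(t)}\gtrsim N^{-2}e^{Ns\tau'/20}\longrightarrow\infty.
\]

\paragraph{Case (b).}
Fix $\Phi_0\in C_c^\infty((0,120))$ that increases from $0$ to $7$ and then decreases to $0$, with $|\Phi_0'|\le1/8$. Let $n:=\lfloor\tau/120\rfloor$. Since $\tau\ge M\ge120$, we have
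\begin{equation}\label{eq:sn}
sn\ge s\tau/240\ge4K+65.
\end{equation}
For $i=1,\dots,n$ we define
\[
\Phi(t):=(-1)^{i-1}\Phi_0(t-120(i-1))\qquad\text{on }I_i:=[120(i-1),120i].
\]
We set $\Phi:=0$ at later times and $\lambda:=\Phi'$.

Let $i$ be odd, and let $J_i\subset I_i$ be the interval where $\Phi\ge3$. By Lemma \ref{lem:shear}, on $I_i$ the coefficients of \eqref{eq:w} differ by $O(\eps^6)$ from those of the triangular system
\[
\dot w_1=-\mathbf 1_{J_i}\,\partial_1v_2\,w_2,\qquad\dot w_2=0.
\]
The solution operator of the latter is a shear of norm $O(1/\eps)$. By Duhamel's formula, $|U(t,t')|\lesssim1/\eps$ for $t'\le t$ in $I_i$, and the two solution operators differ by $O(\eps^4)$. Thus the passage through $I_i$ acts as
\begin{equation}\label{eq:kick}
w\longmapsto(w_1-A_iw_2,\ w_2)+O(\eps^4|w|),\qquad A_i:=\int_{J_i}\partial_1v_2\di t.
\end{equation}

We now estimate $A_i$. Let $\phi_i$ be the value of $\zeta_1/\eps^{13}$ at the initial time of $J_i$. Since $|v_1|\lesssim\eps^{15}$, this phase varies by $O(\eps^2)$ during $J_i$. Hence
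\[
A_i=\frac{c_0}\eps\cos\phi_i\int_{J_i}re^{-r}\di t+O(N).
\]
Moreover $\log r=13N-2\Gamma(t)+O(\eps^5)$. The function $13N-2\Gamma$ has Lipschitz constant $O(N)$, and within $J_i$ it goes from $7N+O(1)$ to $-N+O(1)$. So it spends a time $\gtrsim1/N$ in $[-1,1]$, and the integral is $\gtrsim1/N$. Therefore
\begin{equation}\label{eq:Ai}
|\cos\phi_i|\ge1/N\quad\Longrightarrow\quad|A_i|\gtrsim N^{-2}\eps^{-1}.
\end{equation}
For even $i$ the same statements hold with the two indices exchanged. After time $120n$ the solution operator is $\mathrm{Id}+O(\eps^6)$.

The set $\{\zeta\in D:|\cos(\zeta_1/\eps^{13})|<1/N\}$ has measure $O(\eps^{10}/N)$, and the flow preserves area. So the trajectories starting in $P$ for which $|\cos\phi_i|\ge1/N$ for all $i\le n$ fill a set of measure $\gtrsim\eps^{10}$. Consider one of them. If $i$ is odd and $|w_2|\ge|w_1|$ at the beginning of $I_i$, then by \eqref{eq:kick} and \eqref{eq:Ai} we have $|w_1|\ge|w_2|$ at its end, and $|w|$ has grown by a factor $\gtrsim N^{-2}\eps^{-1}$. The symmetric statement holds for even $i$. By induction, for all $t\in[\tau,2\tau]$,
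\begin{equation}\label{eq:lower}
|\nabla\theta_t|\gtrsim N^{-2n}\,ak\,\eps^{-n}\qquad\text{on a set of measure }\gtrsim\eps^{10}.
\end{equation}
On the other hand $\mathcal U(t,t')\,\mathcal U(t',0)\lesssim\eps^{-n-1}$, so \eqref{eq:hessian} gives
\begin{equation}\label{eq:upper}
\norm{\nabla^2\theta_t}_{L^\infty}\lesssim ak^2\eps^{-2n-2}.
\end{equation}

Fix $t\in[\tau,2\tau]$ and choose $j$ such that \eqref{eq:lower} holds for $\partial_j\theta_t$. Let $h$ be the vector of length $\rho k^{-1}\eps^{n+3}$ in the direction of $x_j$. Now $\Gamma(t)=O(1)$, so on $D$ the translation by $h$ increases $\zeta_j$ by an amount $\simeq k^{-1}\eps^{n+3}$. By Taylor's formula, \eqref{eq:lower} and \eqref{eq:upper},
\[
|\omega_t(x+h)-\omega_t(x)|\ge C^{-1}N^{-2n}a\eps^3-Ca\eps^4\ge a\eps^4
\]
on a set of area $\gtrsim\rho^2\eps^{10}$. Since $|h|\le\eps^n$, we deduce from \eqref{eq:sn} that
\[
[\omega_t]_{s,1}\gtrsim\eps^{4K+64-sn}\ge\eps^{-1}\longrightarrow\infty.
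\]
This proves Proposition \ref{prop:inflation}. \qed

\appendix
\section{Appendix}

We prove here the estimates on the Biot--Savart law used above. Throughout, $f$ is a bounded odd-odd function on $\R^2$ supported in $B_1$, and $x\in Q\cap B_1$.

\begin{lemma}\label{lem:basic}
The following bounds hold.
\begin{itemize}
\item[(i)] $|V[f](x)|\lesssim(1+|\xi|)\norm f_{L^\infty}$.
\item[(ii)] If $f|_Q$ is supported in a strip of width $\delta\le1/2$, then $|b[f]|\lesssim\delta\log(1/\delta)\norm f_{L^\infty}$.
\end{itemize}
\end{lemma}

\begin{proof}
The component $b_i[f]$ is log-Lipschitz and vanishes on $\{x_i=0\}$, which gives (i). For (ii), integrate $|x-x'|^{-1}$ over the intersection of $B_1$ with the strip and with its reflections.
\end{proof}

\begin{lemma}\label{lem:far}
Let $j\in\{0,1,2\}$.
\begin{itemize}
\item[(i)] If $|x-x'|\ge\frac14\max\{|x|,|x'|\}$ for all $x'\in Q\cap\supp f$, then $|\nabla_\xi^jV[f](x)|\lesssim\int|f|\di\xi'$.
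\item[(ii)] If $f$ vanishes in $B_r$ with $r\ge2|x|$, then
\[
\big|\nabla^j_\xi\big(V[f]-\gamma\,\e\big)(x)\big|\lesssim\frac{|x|^2}{r^2}\norm f_{L^\infty},
\qquad\gamma:=\frac4\pi\int_Q\frac{x_1'x_2'}{|x'|^4}f(x')\di x'.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The Green function of the quadrant is
\[
G(x,x')=-\frac1{4\pi}\log\Big(1+\frac{16x_1x_2x_1'x_2'}{|x-x'|^2|x+x'|^2}\Big).
\]
It is analytic on $\{(x,x')\in\R^4:x\ne(\pm x_1',\pm x_2')\}$ and odd in each of the four variables. Hence $\mathcal G:=G/(x_1x_2x_1'x_2')$ is smooth on this set, even in each variable and homogeneous of degree $-4$. Moreover $\mathcal G(0,x')=-\frac4\pi|x'|^{-4}$.

The stream function of $f$ is $x_1x_2\Psi$, where
\[
\Psi(x)=\int_Q\mathcal G(x,x')\,x_1'x_2'f(x')\di x',
\qquad\text{so that}\qquad
V[f]=(-\Psi-\partial_{\xi_2}\Psi,\ \Psi+\partial_{\xi_1}\Psi).
\]
In case (i), homogeneity shows that $\mathcal G$ and its $\xi$-derivatives are $O(|x'|^{-4})$. We conclude because $\di x'=x_1'x_2'\di\xi'$. In case (ii), evenness shows that $\mathcal G(x,x')-\mathcal G(0,x')$ and its $\xi$-derivatives are $O(|x|^2|x'|^{-6})$, and we integrate over $|x'|\ge r$.
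\end{proof}

The next lemma is a version of the key lemma of \cite{KS,Z} for slowly varying profiles. For us it is essential that the error stays bounded near the axes.

\begin{lemma}\label{lem:slow}
Let $F$ be Lipschitz with compact support in $(-\infty,-1]^2$, and let $f=\frac\pi2F(\xi/N)$ in $Q$. Then, for $L\ge1$, $N\geq 3$ and $\xi\in[-LN,-N]^2$,
\[
V[f]=N\Big(\int_{\max\{\xi_1,\xi_2\}/N}^\infty F(\sigma,\sigma)\di\sigma\Big)\,\e+O(1),
\]
where the constant depends only on $L$ and $\norm F_{W^{1,\infty}}$.
\end{lemma}

\begin{proof}
By symmetry we may assume $x_2\le x_1$. By Lemma \ref{lem:far}(ii), the part of $f$ outside $B_{8x_1}$ contributes $\gamma\,\e+O(1)$. In polar coordinates,
\[
\gamma=\int_{\log(8x_1)}^0\int_0^{\pi/2}\sin(2\vartheta)\,F\Big(\frac{\sigma+\log\cos\vartheta}N,\frac{\sigma+\log\sin\vartheta}N\Big)\di\vartheta\di\sigma.
\]
The inner integral equals $F(\sigma/N,\sigma/N)+O(1/N)$, and the outer one runs over an interval of length at most $LN$. This gives the main term.

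Let $\tilde f$ be the part of $f$ inside $B_{8x_1}$. It remains to show that $V[\tilde f](x)=O(1)$. By scaling we may assume $x_1=1$. Then $|b_1[\tilde f](x)|\lesssim1$, and we must prove that $|b_2[\tilde f](x)|\lesssim x_2$. As $b_2[\tilde f](1,0)=0$, it is enough to bound $\nabla b_2[\tilde f]$ on the segment $\{1\}\times[0,1]$.

Take $\varphi\in C_c^\infty((\frac12,2)\times(-2,2))$ equal to $1$ near this segment. The source $(1-\varphi)\tilde f$ is bounded and lies at positive distance from the segment, so its velocity has bounded gradient there. The function $b_2[\varphi\tilde f]$ is the Newtonian potential of $\partial_{x_1}(\varphi\tilde f)$. This derivative is bounded, because $|x_1\partial_{x_1}f|\lesssim1$. Hence $\nabla b_2[\varphi\tilde f]$ is bounded as well.
\end{proof}

\begin{lemma}\label{lem:flat}
Assume that $f$ is supported in $\{|x_2'|\le\delta\}$ and that $x_2\ge4\delta$. Then
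\[
|\nabla_x^jb[f](x)|\lesssim\delta^2x_2^{-1-j}\norm f_{L^\infty},\qquad j=0,1,2.
\]
Moreover, with $\kappa(z):=z(1+z^2)^{-2}$,
\begin{equation}\label{eq:flat}
\partial_{x_1}b_2[f](x)=\frac2{\pi x_2^2}\int_0^\delta\int_\R\kappa'(z)f(x_1-x_2z,x_2')\di z\ x_2'\di x_2'+O\Big(\frac{\delta^4}{x_2^4}\norm f_{L^\infty}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar x':=(x_1',-x_2')$. The Green function of the upper half plane is $G_+=\frac1{2\pi}\log\frac{|x-x'|}{|x-\bar x'|}$, and
\[
|\nabla_xG_+|=\frac{x_2'}{\pi|x-x'||x-\bar x'|}.
\]
Integrating over $0<x_2'<\delta$, we get $|b[f]|\lesssim\delta^2x_2^{-1}\norm f_{L^\infty}$ on the ball of radius $x_2/2$ centered at $x$. Since $b[f]$ is harmonic there, the bounds on its derivatives follow.

With $z:=(x_1-x_1')/x_2$ and $\beta:=x_2'/x_2\le1/4$, a direct computation gives
\[
\partial_{x_1}G_+=\frac{2x_2'}{\pi x_2^2}\cdot\frac z{(1+z^2+\beta^2)^2-4\beta^2}.
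\]
The $z$-derivative of the last fraction is $\kappa'(z)+O(\beta^2(1+z^4)^{-1})$. Differentiating once more in $x_1$ and integrating against $f$ gives \eqref{eq:flat}.
\end{proof}

\end{document}
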